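\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dH}{\mathbb{H}}
\newcommand{\wg}{\widehat{g}}
\newcommand{\bX}{\overline{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\p}{\partial}
\newcommand{\LB}{\langle}
\newcommand{\RB}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dvol}
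\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Poincar\'e-Einstein fillings of $S^1\times S^{n-1}$]{The sharp uniqueness threshold for Poincar\'e-Einstein fillings of $S^1\times S^{n-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 3$. We prove that the product of a circle of radius $\lambda$ and the unit sphere $S^{n-1}$ has a unique Poincar\'e-Einstein filling if and only if $\lambda>1/\sqrt{n(n-2)}$. At the threshold there are exactly two fillings, the hyperbolic one and the critical AdS-Schwarzschild space. No assumption is made on the curvature, topology or symmetry of the filling. This answers a question of Chang, Yang and Zhang.

For every $\lambda$ we also show that a non-hyperbolic filling has finite fundamental group and, in dimension four, Weyl energy bounded below by an absolute constant. Below the threshold, the large AdS-Schwarzschild space is the unique filling of maximal mass. The main tool is a maximum principle for distance non-increasing maps from the filling to the two-dimensional factor of a black hole metric.
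\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{Background and main results}

A Poincar\'e-Einstein manifold is a conformally compact manifold $(X^{n+1},g)$ with $\Ric_g=-ng$. It is called a filling of its conformal infinity $(M^n,[\wg])$. One would like to know how many fillings a given conformal manifold has. The round sphere has exactly one \cite{Qing,DJ,LQS}. Nearby conformal classes can be filled by the theorem of Graham and Lee \cite{GL}, while index theory obstructs the existence of fillings on certain manifolds \cite{GH,GHS}.

The basic example of non-uniqueness, due to Hawking and Page \cite{HP}, is the cylinder $S^1\times S^{n-1}$ with the metric
\[
\wg_\lambda=\lambda^2d\vartheta^2+g_c,\qquad \vartheta\in\dR/2\pi\dZ,
\]
where $g_c$ is the unit round metric. Throughout the paper $n\geq3$, and we put
\[
\lambda_n=\frac{1}{\sqrt{n(n-2)}}.
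\]
For every $\lambda>0$ there is a hyperbolic filling $(S^1\times D^n,g_\lambda)$. For $\lambda<\lambda_n$ there are also two AdS-Schwarzschild fillings on $D^2\times S^{n-1}$, the \emph{small} and the \emph{large} one. They merge into the \emph{critical} one at $\lambda=\lambda_n$.

Chang, Yang and Zhang \cite{CYZ} proved that a filling of the cylinder is hyperbolic if it has non-positive sectional curvature. They deduced the same conclusion when $\lambda$ exceeds a non-explicit constant $\lambda_0(n)$, and when the Weyl energy is small compared with the Yamabe constant of the boundary. They asked for the best value of $\lambda_0$, and in particular whether it is $1/\sqrt3=\lambda_3$ \cite[Question 6.2]{CYZ}. Harvie and Wang \cite{HW} confirmed this value, with rigidity at the threshold, for four-dimensional fillings that come from static vacuum black holes with at most one spherical horizon component. Their proof uses inverse mean curvature flow in the three-dimensional static slice. For a general filling there is no such slice. Nor is there a general principle extending the symmetries of the boundary to the filling, as the examples of Delay \cite{Delay} show.

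Our first result answers the question for all fillings and in all dimensions.

\begin{Thm}\label{t:threshold}
Let $(X^{n+1},g)$ be a Poincar\'e-Einstein filling of $(S^1\times S^{n-1},[\wg_\lambda])$.
\begin{enumerate}
\item If $\lambda>\lambda_n$, then $(X,g)$ is isometric to $(S^1\times D^n,g_\lambda)$.
\item If $\lambda=\lambda_n$, then $(X,g)$ is isometric to $(S^1\times D^n,g_\lambda)$ or to the critical AdS-Schwarzschild space.
\end{enumerate}
Consequently, the filling is unique if and only if $\lambda>\lambda_n$.
\end{Thm}

The next theorem holds for every $\lambda$. It replaces the curvature hypothesis in the main theorem of \cite{CYZ} by a topological condition which is also necessary.

\begin{Thm}\label{t:topology}
Let $(X^{n+1},g)$ be a Poincar\'e-Einstein filling of $(S^1\times S^{n-1},[\wg_\lambda])$. Then either $(X,g)$ is isometric to $(S^1\times D^n,g_\lambda)$, or $\pi_1(X)$ is a finite cyclic group of order at most $\lambda_n/\lambda$. In particular, every aspherical filling is hyperbolic.
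\end{Thm}

\begin{remark}
Non-positively curved fillings are aspherical, and so are fillings diffeomorphic to $S^1\times D^n$. Thus Theorem \ref{t:topology} contains \cite[Theorem 1]{CYZ} and answers \cite[Question 6.1]{CYZ}. The finiteness of $\pi_1(X)$ comes from a short covering argument, with the same ingredients as the large circle theorem of \cite{CYZ}. The bound on its order depends on Theorem \ref{t:threshold}.
\end{remark}

Theorem \ref{t:threshold} is deduced from a statement about general conformal infinities. If $(N^{n-1},g_N)$ is closed with $\Ric_{g_N}=(n-2)g_N$, we write $\cB_a(N)$ for the AdS-Schwarzschild space with cross-section $N$ and horizon radius $a$; see Section \ref{ss:models}. The critical radius is $a_n=\sqrt{(n-2)/n}$.

\begin{Thm}\label{t:general}
Let $(X^{n+1},g)$ be a Poincar\'e-Einstein filling of $(M^n,[\wg])$, and let $\lambda\geq\lambda_n$. Suppose that $\vartheta:(M,\wg)\to\dR/2\pi\dZ$ is a harmonic map such that
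\begin{equation}\label{e:hyp}
\lambda|d\vartheta|_{\wg}\leq1,\qquad R_{\wg}\geq(n-1)\big(n-2\lambda^2|d\vartheta|_{\wg}^2\big),
\end{equation}
where $R_{\wg}$ is the scalar curvature. Then one of the following holds.
\begin{enumerate}
\item The map $\vartheta$ extends to a continuous map $\bX\to\dR/2\pi\dZ$.
\item $\lambda=\lambda_n$, and there is a closed manifold $N$ with $\Ric_{g_N}=(n-2)g_N$ such that $(M,\wg)$ is isometric to $(S^1\times N,\lambda^2d\vartheta^2+g_N)$ and $(X,g)$ is isometric to $\cB_{a_n}(N)$.
\end{enumerate}
\end{Thm}

\begin{remark}
Condition \eqref{e:hyp} holds on any product of a circle of radius $\lambda$ with a manifold of scalar curvature at least $(n-1)(n-2)$. This yields sharp non-existence results. For example, $S^1\times\mathbb{CP}^2$ with the normalized product metric has a filling, on any manifold whatsoever, if and only if $\lambda\leq1/\sqrt{15}$. See Section \ref{s:examples}.
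\end{remark}

For $\lambda<\lambda_n$ we do not obtain a classification, but the method singles out the large black hole. A filling of the cylinder has a mass function $\mathfrak m:S^{n-1}\to\dR$, defined in \eqref{e:mass}. It vanishes for the hyperbolic filling and equals the constant $a^{n-2}(1+a^2)$ for $\cB_a(S^{n-1})$.

\begin{Thm}\label{t:mass}
Let $\lambda<\lambda_n$, and let $a_+=\big(1+\sqrt{1-n(n-2)\lambda^2}\big)/(n\lambda)$ be the horizon radius of the large AdS-Schwarzschild filling. Then every Poincar\'e-Einstein filling of $(S^1\times S^{n-1},[\wg_\lambda])$ satisfies
\[
\mathfrak m(y)\leq a_+^{n-2}(1+a_+^2)\qquad\text{for all }y\in S^{n-1}.
\]
If equality holds at one point, then the filling is isometric to $\cB_{a_+}(S^{n-1})$.
\end{Thm}

Finally, in dimension four we obtain a Weyl energy gap which is uniform as the circle collapses. This answers \cite[Question 6.3]{CYZ}. The norm of the Weyl tensor is normalized as in Theorem \ref{t:CGB}.

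\begin{Thm}\label{t:weyl}
If $(X^4,g)$ is a non-hyperbolic Poincar\'e-Einstein filling of $(S^1\times S^2,[\wg_\lambda])$, then
\[
\int_X|W_g|^2\dvol_g\geq16\pi^2-\frac{32\pi^2}{3\sqrt3}\,\lambda\geq\frac{112\pi^2}{9}.
\]
\end{Thm}

We now describe the proof of Theorem \ref{t:general}. An AdS-Schwarzschild space is a warped product $\Sigma\times_sN$ over a rotationally symmetric surface $\Sigma$. The projection $\Phi$ onto $\Sigma$ is $1$-Lipschitz, and its tension field satisfies
\begin{equation}\label{e:main}
\tau(\Phi)=\big(n+1-|d\Phi|^2\big)\nabla\log s.
\end{equation}
We solve this equation on an arbitrary filling, with the target moving in a one-parameter family. The first target is the hyperbolic plane, for which \eqref{e:main} is linear. A Bochner formula shows that the Lipschitz bound cannot be lost in the interior. It is not lost at infinity as long as a certain coefficient of the target is at most $1$, and the maximum of this coefficient along the family is $(\lambda_n/\lambda)^2$. So if $\lambda>\lambda_n$, we can continue until the tip of $\Sigma$ is too deep to be reached by a $1$-Lipschitz map. The angular coordinate of $\Phi$ then extends $\vartheta$.

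Several ingredients have precedents. In the linear case our Bochner formula reduces to the one used by Lee \cite{Lee} and Qing \cite{Qing} for solutions of $\Delta u=(n+1)u$. Lee and Tam \cite{LT} obtained rigidity theorems from the preservation of a Lipschitz bound along the harmonic map heat flow. Comparison with a model black hole of the same surface gravity is a standard device for static metrics; see Chru\'sciel and Simon \cite{CS}. For toroidal boundaries, Brendle and Hung \cite{BH} proved a sharp inequality involving the length of a boundary circle, by minimal surface methods.

\subsection{Organization of the paper}
Section \ref{s:prelim} fixes the notation and describes the model metrics. In Section \ref{s:maps} we construct the maps $\Phi$ and prove Theorem \ref{t:general}. The remaining theorems are proved in Section \ref{s:rigidity}. Section \ref{s:examples} contains examples, and Section \ref{s:questions} states what is left open.

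\section{Preliminaries}\label{s:prelim}

\subsection{Basics of Poincar\'e-Einstein manifolds}

Let $X$ be the interior of a compact connected manifold $\bX$ with boundary $M$. A metric $g$ on $X$ with $\Ric_g=-ng$ is \emph{Poincar\'e-Einstein} if, for a defining function $\rho$ of $M$, the metric $\rho^2g$ extends to a $C^2$ metric on $\bX$. We always assume that the induced conformal class on $M$ contains a smooth metric $\wg$. By \cite{CDLS} and \cite{FG}, on a collar of $M$ we can write
\begin{equation}\label{e:FG}
g=x^{-2}(dx^2+h_x),\qquad h_x=\wg-x^2P+O(x^3).
\end{equation}
Here $P$ is the Schouten tensor of $\wg$, and the error remains $O(x^3)$ under $x\p_x$ and under derivatives along $M$. We put
\[
J=\Tr_{\wg}P=\frac{R_{\wg}}{2(n-1)},\qquad r=-\log x,\qquad X_\epsilon=\{x\geq\epsilon\},
\]
where $x$ is extended to a smooth positive function on $X$. For small $\epsilon$, the domain $X_\epsilon$ is compact and connected. A function $f$ on $M$ is regarded as a function on the collar which does not depend on $x$. With $\Delta=\Tr_g\nabla^2$, we have $|\nabla r|=1$ on the collar, and
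\begin{equation}\label{e:asym}
\Delta r=n+Jx^2+O(x^3),\quad \Delta f=x^2\Delta_{\wg}f+O(x^4),\quad |\nabla f|^2=x^2|df|^2_{\wg}+O(x^4).
\end{equation}

Let $L=\Delta-(n+1)$. For smooth functions $f$ and $\alpha$ on $M$, \eqref{e:asym} gives
\begin{equation}\label{e:Lexp}
L(x^{-1}f+x\alpha)=\big(Jf+\Delta_{\wg}f-2n\alpha\big)x+O(x^2).
\end{equation}

\begin{lemma}\label{l:linear}
Let $q\in\{0,1,2\}$. There is a constant $C$, independent of the small number $\epsilon$, with the following property. If $u\in C^2(X_\epsilon)$ vanishes on $\p X_\epsilon$ and $|Lu|\leq x^q$, then $|u|+|\nabla u|\leq Cx^q$.
\end{lemma}

\begin{proof}
The maximum principle gives $|u|\leq C$. By \eqref{e:asym},
\[
Lx^q=\big((q+1)(q-n-1)+O(x^2)\big)x^q\leq-x^q
\]
on a fixed collar. Comparison with a multiple of $x^q$ on this collar gives $|u|\leq Cx^q$. By \eqref{e:FG}, the manifolds with boundary $X_\epsilon$ have uniformly bounded geometry, and $x$ changes by a bounded factor on unit balls. The gradient bound therefore follows from the local interior and boundary $W^{2,p}$ estimates.
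\end{proof}

The following three known results are used only in Section \ref{s:rigidity}. We write $\cY$ for the Yamabe constant and put $\cY_0=\cY(S^n,[g_c])$.

\begin{theorem}[\cite{WY,CG}]\label{t:WY}
If $\cY(M,[\wg])>0$, then $M$ is connected and $\pi_1(M)\to\pi_1(\bX)$ is surjective.
\end{theorem}

\begin{theorem}[\cite{DJ,LQS}]\label{t:LQS}
If $g$ is smoothly conformally compact and $\cY(M,[\wg])>0$, then every geodesic ball in $X$ satisfies
\[
\Vol_g(B_R(p))\geq\big(\cY(M,[\wg])/\cY_0\big)^{n/2}\Vol_{\dH^{n+1}}(B_R).
\]
\end{theorem}

\begin{theorem}[\cite{Anderson}]\label{t:CGB}
If $n=3$, then
\[
8\pi^2\chi(X)=\int_X|W_g|^2\dvol_g+6\mathcal V,
\]
where the renormalized volume $\mathcal V$ is the constant term in the expansion of $\Vol_g(X_\epsilon)$ as $\epsilon\to0$.
\end{theorem}

\subsection{The model metrics}\label{ss:models}

The hyperbolic filling of the cylinder is
\[
g_\lambda=x^{-2}(dx^2+h_x^0),\qquad h^0_x=\Big(1+\frac{x^2}4\Big)^2\lambda^2d\vartheta^2+\Big(1-\frac{x^2}4\Big)^2g_c,\qquad 0<x\leq2.
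\]
The terms of $h_x$ of order less than $n$, and the coefficient of $x^n\log x$, are locally determined by $\wg$ \cite{FG}. Hence every filling of $(S^1\times S^{n-1},[\wg_\lambda])$ is smoothly conformally compact, and $h_x=h^0_x+x^nT+o(x^n)$ for a tensor $T$ on the boundary. With $E=\lambda^{-1}\p_\vartheta$, we define
\begin{equation}\label{e:mass}
\mathfrak m(y)=-\frac{n}{n-1}\cdot\frac1{2\pi}\int_0^{2\pi}T(E,E)(\vartheta,y)\,d\vartheta,\qquad y\in S^{n-1}.
\end{equation}

\begin{definition}
Let $a,\kappa>0$, and let $V$ be a smooth function on $[a,\infty)$ with $V(a)=0$, $V'(a)=2\kappa$ and $V'>0$. The \emph{cigar} defined by $V$ is the plane $\Sigma=\dR^2$, with coordinate $Y=\sqrt{s^2-a^2}\,e^{i\theta}$ and metric
\[
\gamma=\frac{ds^2}{V(s)}+\frac{V(s)}{\kappa^2}\,d\theta^2.
\]
The point $Y=0$ is its \emph{tip}.
\end{definition}

The condition $V'(a)=2\kappa$ makes $\gamma$ smooth at the tip, and $s=\sqrt{a^2+|Y|^2}$ is a smooth positive function. We have
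\begin{equation}\label{e:cigar}
|\nabla s|^2=V,\qquad\nabla^2s=\tfrac12V'\gamma,\qquad K=-\tfrac12V'',
\end{equation}
where $K$ is the Gauss curvature. We say that $V$ is of \emph{Kottler type} on an interval if it has the form
\[
V=s^2+k-\mu s^{2-n}
\]
there, for constants $k\in\dR$ and $\mu\geq0$.

Take $k=1$ and $\mu=a^{n-2}(1+a^2)$ on all of $[a,\infty)$, and let $N^{n-1}$ be closed with $\Ric_{g_N}=(n-2)g_N$. The AdS-Schwarzschild space is
\[
\cB_a(N)=(\Sigma\times N,\ \gamma+s^2g_N).
\]
It fills $(S^1\times N,[\lambda^2d\vartheta^2+g_N])$, where $\lambda=1/\kappa$, that is,
\begin{equation}\label{e:temp}
\frac2\lambda=na+\frac{n-2}a.
\end{equation}
This equation has no solution if $\lambda>\lambda_n$, the single solution $a_n$ if $\lambda=\lambda_n$, and two solutions $a_-<a_+$ if $\lambda<\lambda_n$.

Suppose that $V=s^2+1-\mu s^{2-n}$ for large $s$, and let $\varrho(s)$ be the primitive of $V^{-1/2}$ with $\varrho-\log s\to0$ at infinity. Then
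\[
\varrho=\log\frac{s+\sqrt{s^2+1}}2-\frac{\mu}{2n}s^{-n}+o(s^{-n}),
\]
and therefore
\begin{equation}\label{e:Vexp}
x^2V\big|_{\varrho=-\log x}=\Big(1+\frac{x^2}4\Big)^2-\frac{n-1}n\,\mu x^n+o(x^n).
\end{equation}
In particular, $\mathfrak m\equiv\mu$ on $\cB_a(S^{n-1})$.

\section{Contracting Maps to a Cigar}\label{s:maps}

In this section we prove Theorem \ref{t:general}. Until Section \ref{ss:extension} the number $\lambda>0$ is arbitrary, and we work under the following hypothesis.

\begin{assumption}\label{a:main}
$(X^{n+1},g)$ is a Poincar\'e-Einstein filling of $(M,[\wg])$, and $\vartheta:M\to\dR/2\pi\dZ$ is a harmonic map satisfying \eqref{e:hyp}.
\end{assumption}

Let $\Phi$ be a smooth map from a domain in $X$ to a cigar. We write
\[
G=d\Phi\circ d\Phi^*,\qquad e=\Tr G=|d\Phi|^2,\qquad Z=\nabla^\gamma\log s.
\]
Thus $G$ is a symmetric endomorphism of $\Phi^*T\Sigma$, and its largest eigenvalue is the squared operator norm $\|d\Phi\|^2$. We call $\Phi$ a \emph{solution} if it satisfies \eqref{e:main}, that is,
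\[
\tau:=\Tr_g\nabla d\Phi=(n+1-e)Z.
\]
We call it \emph{contracting} if $\|d\Phi\|\leq1$ everywhere. The compositions of $s$, $\theta$, $Y$ and $V$ with $\Phi$ are denoted by the same letters.

\subsection{The maximum principle}

\begin{proposition}\label{p:bochner}
Let $\Phi$ be a contracting solution on a connected open set $U\subset X$, and suppose that $V$ is of Kottler type on a neighborhood of $s(U)$ in $[a,\infty)$. If $\|d\Phi\|=1$ at some point, then $\|d\Phi\|\equiv1$. If in addition $\mu>0$, then
\begin{equation}\label{e:equality}
G\equiv I,\qquad\nabla d\Phi=(g-\Phi^*\gamma)\otimes Z.
\end{equation}
\end{proposition}

\begin{proof}
Put $b=V'/(2s)$. By \eqref{e:cigar} and the form of $V$,
\begin{equation}\label{e:Z}
\nabla_WZ=bW-\LB Z,W\RB Z,\qquad K+b=n(b-1)=\frac{n(n-2)}2\,\mu s^{-n}=:m\geq0.
\end{equation}
Fix $p\in U$ and an orthonormal frame $\{e_i\}$ which is parallel along the geodesics from $p$. Write $A_i=d\Phi(e_i)$ and $A_{ij}=\nabla d\Phi(e_i,e_j)$. Given a vector $\xi\in T_{\Phi(p)}\Sigma$, extend it to a smooth local section of $\Phi^*T\Sigma$ by solving the linear equation
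\[
\nabla_{\dot c}\,\xi=\LB\xi,Z\RB\,d\Phi(\dot c)
\]
along each geodesic $c$ from $p$. Put $v=\LB\xi,Z\RB$, and define a $1$-form $\omega$ by $\omega_i=\LB\xi,A_i\RB$. Then $|\omega|^2=\LB G\xi,\xi\RB$ and $\sum_i\omega_iA_i=G\xi$. All the formulas below hold at $p$.

We have $\nabla_i\xi=vA_i$, so \eqref{e:Z} gives $\nabla_iv=b\,\omega_i$. Differentiating the equation for $\xi$ along the geodesics tangent to the $e_i$ and summing, we get
\[
\Delta\xi=b\,G\xi+v\tau.
\]
Since $\LB\xi,\tau\RB=(n+1-e)v$, it follows that
\begin{equation}\label{e:xi}
\nabla|\xi|^2=2v\,\omega,\qquad\tfrac12\Delta|\xi|^2=(n+1)v^2+b|\omega|^2\geq0.
\end{equation}
Next, $\nabla_i\omega_j=\LB\xi,A_{ij}\RB+v\LB A_i,A_j\RB$ has trace $(n+1)v$. Hence
\begin{equation}\label{e:omega1}
|\nabla\omega|^2=|\nabla\omega-vg|^2+(n+1)v^2.
\end{equation}

The Weitzenb\"ock formula for $d\Phi$, together with $\Ric_g=-ng$, reads
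\[
(\Delta d\Phi)(e_j)=\nabla_j\tau-nA_j+K(GA_j-eA_j).
\]
By \eqref{e:main} and \eqref{e:Z},
\[
\nabla_j\tau=-(\nabla_je)Z+(n+1-e)\big(bA_j-\LB Z,A_j\RB Z\big).
\]
We substitute these into
\[
(\Delta\omega)_j=\LB\Delta\xi,A_j\RB+2v\sum_i\LB A_i,A_{ij}\RB+\LB\xi,(\Delta d\Phi)(e_j)\RB.
\]
The middle term equals $v\nabla_je$ and cancels the corresponding term from $\nabla_j\tau$. The two terms containing $\LB Z,A_j\RB$ cancel as well. What remains is
\[
(\Delta\omega)_j=\big((n+1)b-n\big)\omega_j+(K+b)\big(\LB G\xi,A_j\RB-e\,\omega_j\big).
\]
In two dimensions $G^2-eG=-(\det G)I$, so
\begin{equation}\label{e:omega2}
\LB\omega,\Delta\omega\RB=\big((n+1)b-n\big)|\omega|^2-(K+b)(\det G)|\xi|^2.
\end{equation}
Combining \eqref{e:Z}--\eqref{e:omega2}, we obtain
\begin{equation}\label{e:bochner}
\tfrac12\Delta\big(|\omega|^2-|\xi|^2\big)=|\nabla\omega-vg|^2+m\big(|\omega|^2-(\det G)|\xi|^2\big).
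\end{equation}

Let $\Lambda'\leq\Lambda\leq1$ be the eigenvalues of $G$, and take $\xi(p)$ to be a unit eigenvector for $\Lambda$. The smooth function $\widehat\Lambda=|\omega|^2/|\xi|^2$ satisfies $\widehat\Lambda\leq\Lambda$, with equality at $p$. Insert $|\omega|^2-|\xi|^2=(\widehat\Lambda-1)|\xi|^2$ in \eqref{e:bochner}. By \eqref{e:xi} and $\Lambda\leq1$, we find
\begin{equation}\label{e:support}
\Delta\widehat\Lambda+4v\LB\omega,\nabla\widehat\Lambda\RB\geq2|\nabla\omega-vg|^2+2m\Lambda(1-\Lambda')\geq0.
\end{equation}
Here $|v\omega|\leq|Z|$ is locally bounded. Thus $\Delta\Lambda\geq-4|Z||\nabla\Lambda|$ in the sense of support functions. By the strong maximum principle of Hopf and Calabi \cite{Calabi}, $\Lambda\equiv1$ if $\Lambda$ takes the value $1$.

In that case $\widehat\Lambda$ has a local maximum at $p$, so the left side of \eqref{e:support} is non-positive. If $\mu>0$, this gives $\Lambda'=1$. Every unit vector $\xi(p)$ is then admissible, and $\nabla\omega=vg$ for all of them. This is \eqref{e:equality}.
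\end{proof}

\begin{lemma}\label{l:rigid}
Let $\Sigma$ be the cigar with $V=s^2+1-\mu s^{2-n}$ and tip at $s=a$. Let $\Phi:X\to\Sigma$ be a contracting solution with $sx\to1$ as $x\to0$. If $\|d\Phi\|=1$ at some point, then there is a closed manifold $N$ with $\Ric_{g_N}=(n-2)g_N$ such that $X$ is isometric to $\cB_a(N)$ and $(M,\wg)$ is isometric to $(S^1\times N,\kappa^{-2}d\theta^2+g_N)$.
\end{lemma}

\begin{proof}
Since $\mu=a^{n-2}(1+a^2)>0$, \eqref{e:equality} holds on $X$. So $\Phi$ is a proper Riemannian submersion. If $W$ is horizontal and $S$ is a vertical vector field, then
\[
d\Phi(\nabla_WS)=-\nabla d\Phi(W,S)=0.
\]
Hence the horizontal distribution is integrable. As $\Sigma$ is simply connected, horizontal lifting identifies $X$ with $\Sigma\times N$, where $N$ is a fiber. For vertical fields $S,S'$ we have $d\Phi(\nabla_SS')=-g(S,S')Z$. Thus, for the horizontal lift $W$ of a vector field on $\Sigma$,
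\[
(\mathcal L_Wg)(S,S')=2W(\log s)\,g(S,S').
\]
Therefore $g=\gamma+s^2g_N$ for a fixed metric $g_N$. The vertical part of the Einstein equation is
\[
\Ric_{g_N}=\big(sV'+(n-2)V-ns^2\big)g_N=(n-2)g_N.
\]

Finally, the metric completion of $(X,s^{-2}\gamma+g_N)$ has boundary $(S^1\times N,\kappa^{-2}d\theta^2+g_N)$. On the other hand, $s^{-2}g=(sx)^{-2}x^2g$ extends continuously to $\bX$ and induces $\wg$ on $M$. The two boundaries are therefore isometric.
\end{proof}

\subsection{A family of cigars}\label{ss:family}

For $0\leq\delta\leq\frac14$, put $\kappa=(1+\delta)/\lambda$. For $0<a\leq\kappa$, put
\begin{equation}\label{e:params}
k_0=k_0(a,\delta)=\frac{a(2\kappa-na)}{n-2},\qquad\mu=\frac{2a^{n-1}(\kappa-a)}{n-2}\geq0.
\end{equation}
These are the values for which $s^2+k_0-\mu s^{2-n}$ vanishes at $s=a$ with derivative $2\kappa$. Note that $k_0(a,0)=1$ is equivalent to \eqref{e:temp}, and that
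\begin{equation}\label{e:max}
\max_ak_0(a,0)=\frac{1}{n(n-2)\lambda^2}=\Big(\frac{\lambda_n}{\lambda}\Big)^2.
\end{equation}

To treat the borderline cases as well, we truncate $k_0$ near infinity. Fix a smooth function $\zeta$ with $\zeta=0$ on $(-\infty,\frac12]$ and $\zeta=1$ on $[1,\infty)$. Define
\begin{equation}\label{e:V}
k=\min\{k_0,1-4\delta\},\qquad V(s)=s^2+k_0-\mu s^{2-n}-(k_0-k)\,\zeta(s-a).
\end{equation}
Then $V$ is of Kottler type on $[a+1,\infty)$, and on all of $[a,\infty)$ if $k=k_0$.

For the rest of the construction, fix $a_1\in(0,1/\lambda)$ such that
\begin{equation}\label{e:a1}
k_0(a,0)\leq1\qquad\text{for all }a\in[a_1,1/\lambda].
\end{equation}
We consider the compact parameter sets
\[
\mathcal P_\eta=\{(a,\delta):0\leq\delta\leq\eta,\ a_1-\eta\leq a\leq\kappa\}.
\]
By \eqref{e:a1}, the maximum of $k_0-k$ on $\mathcal P_\eta$ tends to $0$ as $\eta\to0$. So we can fix $\eta_0<\min\{\frac14,\frac{a_1}2\}$ such that $V'>0$ for all parameters in $\mathcal P_{\eta_0}$. We denote the resulting cigars by $\Sigma_{a,\delta}$. In the coordinate $Y$, their metrics depend continuously on $(a,\delta)$ in $C^\infty_{\rm loc}$. Uniformly in the parameters and in $s\geq a$,
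\begin{equation}\label{e:Vasym}
V=s^2+k+O(s^{-1}),\qquad V'=2s+O(s^{-2}).
\end{equation}

Define functions $\sigma\geq0$ and $\alpha$ on $M$ by
\[
\sigma=\kappa^{-1}|d\vartheta|_{\wg},\qquad 2n\alpha=J-(n-\sigma^2)k.
\]
Near $M$, put
\[
\bar s=x^{-1}+\alpha x,\qquad\bar Y=\sqrt{\bar s^2-a^2}\,e^{i\vartheta},
\]
and extend $\bar s$ and $\bar Y$ to $X$ using a fixed cutoff function. By \eqref{e:Lexp},
\begin{equation}\label{e:Lsbar}
L\bar s=(n-\sigma^2)kx+O(x^2).
\end{equation}
We shall study the Dirichlet problem
\begin{equation}\label{e:D}
\Phi:X_\epsilon\to\Sigma_{a,\delta},\qquad\tau(\Phi)=(n+1-e)Z,\qquad Y=\bar Y\ \text{ on }\p X_\epsilon.
\end{equation}
Its solutions are understood to be smooth up to the boundary.

\subsection{Estimates near the conformal infinity}

In this subsection, all constants are independent of $(a,\delta)\in\mathcal P_{\eta_0}$ and of the small number $\epsilon$.

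\begin{lemma}\label{l:boundary}
There are constants $C$ and $x_1>0$ such that every contracting solution of \eqref{e:D} satisfies
\begin{equation}\label{e:est}
|s-\bar s|\leq Cx^2\ \text{ on }X_\epsilon,\qquad|\theta-\vartheta|\leq Cx^3\ \text{ on }\{\epsilon\leq x\leq x_1\}.
\end{equation}
Moreover, for each $\delta>0$ there is $\epsilon_1(\delta)>0$, independent of $a$, such that $\|d\Phi\|<1$ on $\p X_\epsilon$ whenever $\epsilon\leq\epsilon_1(\delta)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the radial coordinate.} By \eqref{e:main} and \eqref{e:cigar},
\[
\Delta s=(n+1-e)\frac Vs+\frac e2V'.
\]
Since $0\leq e\leq2$, \eqref{e:Vasym} gives
\begin{equation}\label{e:Ls}
Ls=(n+1-e)\frac ks+O(s^{-2}).
\end{equation}
As $s\geq a_1/2$, the function $L(s-\bar s)$ is bounded. Lemma \ref{l:linear} with $q=0$ gives $|s-\bar s|\leq C$, and hence $1/s\leq Cx$. Then $L(s-\bar s)=O(x)$, and Lemma \ref{l:linear} with $q=1$ gives
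\begin{equation}\label{e:s1}
s=x^{-1}+O(x),\qquad\nabla s=x^{-1}\nabla r+O(x).
\end{equation}
Fix $x_1$ so small that $s\geq a+1$ on the collar $\{\epsilon\leq x\leq2x_1\}$. There we have
\begin{equation}\label{e:logV}
\nabla\log V=2\nabla r+O(x^2).
\end{equation}

\emph{Step 2: the angular coordinate.} On this collar, $\theta-\vartheta$ lifts to a real function $w$ which vanishes on $\p X_\epsilon$. Since $\Phi$ is contracting, $|\nabla\theta|\leq\kappa V^{-1/2}\leq Cx$. Integrating along the $r$-lines, we get $|w|\leq Cx$.

The vector field $\p_\theta$ is a Killing field of $\gamma$ and is orthogonal to $Z$. So the $1$-form $\LB d\Phi,\p_\theta\RB$ is divergence-free, that is,
\[
\Div(V\nabla\theta)=0.
\]
Because $\vartheta$ is harmonic on $M$, \eqref{e:asym} gives $\Delta\vartheta=O(x^4)$. With \eqref{e:logV} we obtain
\[
(\Delta+2\p_r)w=O(x^3).
\]
On the other hand,
\[
(\Delta+2\p_r)x^3=\big(3-3n+O(x^2)\big)x^3\leq-x^3,
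\]
after decreasing $x_1$ if necessary. The maximum principle and the local gradient estimates, as in Lemma \ref{l:linear}, yield
\begin{equation}\label{e:w}
|w|+|\nabla w|\leq Cx^3\qquad\text{on }\{\epsilon\leq x\leq x_1\}.
\end{equation}

\emph{Step 3: the matrix $G$.} In the orthonormal coframe $(V^{-1/2}ds,\ \kappa^{-1}V^{1/2}d\theta)$, the estimates \eqref{e:s1} and \eqref{e:w} give
\begin{align*}
G_{11}&=V^{-1}|\nabla s|^2=1+O(x^2),\\
G_{12}&=\kappa^{-1}\LB\nabla s,\nabla\theta\RB=O(x^2),\\
G_{22}&=\kappa^{-2}V|\nabla\theta|^2=\sigma^2+O(x^2).
\end{align*}
Thus $e=1+\sigma^2+O(x^2)$. Now \eqref{e:Lsbar} and \eqref{e:Ls} show that $L(s-\bar s)=O(x^2)$. Lemma \ref{l:linear} with $q=2$ gives
\[
|s-\bar s|+|\nabla(s-\bar s)|\leq Cx^2,
\]
which completes the proof of \eqref{e:est}. It also gives $|\nabla s|^2=x^{-2}-2\alpha+O(x)$ and $V=x^{-2}+2\alpha+k+O(x)$. Hence
\begin{equation}\label{e:G11}
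1-G_{11}=(4\alpha+k)x^2+O(x^3)=\frac{2J-(n-2\sigma^2)k}{n}\,x^2+O(x^3).
\end{equation}

\emph{Step 4: strictness at the boundary.} Put $\sigma_0=\lambda|d\vartheta|_{\wg}$, so that $\sigma=\sigma_0/(1+\delta)$. Hypothesis \eqref{e:hyp} says that $\sigma_0\leq1$ and $2J\geq n-2\sigma_0^2$. In particular $2J\geq1$. Therefore
\[
0<n-2\sigma^2\leq2J+4\delta\leq2J(1+4\delta).
\]
Since $k\leq1-4\delta$, we get $2J-(n-2\sigma^2)k\geq16\delta^2$. Also $1-\sigma^2\geq\delta$. On $\p X_\epsilon$ we thus have
\[
1-G_{11}\geq\frac{16\delta^2}n\epsilon^2-C\epsilon^3,\qquad1-G_{22}\geq\delta-C\epsilon^2,\qquad|G_{12}|\leq C\epsilon^2.
\]
So $I-G$ is positive definite there if $\epsilon$ is small in terms of $\delta$.
\end{proof}

The next lemma treats the first member of the family.

\begin{lemma}\label{l:start}
Let $\delta>0$ and $a=\kappa$. Then \eqref{e:main} is the linear equation $LY=0$. If $\epsilon$ is small in terms of $\delta$, the unique solution of \eqref{e:D} satisfies $\|d\Phi\|<1$ on $X_\epsilon$.
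\end{lemma}

\begin{proof}
Here $\mu=0$ and $k=k_0=-\kappa^2$. With $s=\kappa\cosh t$ we have
\[
\gamma=dt^2+\sinh^2t\,d\theta^2,\qquad Y=\kappa\sinh t\,e^{i\theta}.
\]
For a constant $\phi_0$, the function $u=\operatorname{Re}(e^{-i\phi_0}Y)$ on $\Sigma$ satisfies
\[
\nabla^2u=u\gamma,\qquad du(Z)=u,\qquad|du|_\gamma^2=\kappa^2+u^2.
\]
The first two identities show that $L(u\circ\Phi)=du\big(\tau-(n+1-e)Z\big)$. So \eqref{e:main} is equivalent to $LY=0$. Every nonzero covector on $\Sigma$ is a multiple of some $du$. By the third identity, it therefore suffices to prove that
\[
|\nabla u|^2-u^2<\kappa^2\qquad\text{on }X_\epsilon
\]
for all $\phi_0$, where $u$ now stands for $u\circ\Phi$.

We have
\[
\bar Y=(x^{-1}+\beta x+O(x^3))e^{i\vartheta},\qquad \beta=\alpha-\frac{\kappa^2}2=\frac{J-|d\vartheta|^2_{\wg}}{2n},
\]
and this expansion can be differentiated. Since $\Delta_{\wg}e^{i\vartheta}=-|d\vartheta|^2_{\wg}e^{i\vartheta}$, \eqref{e:Lexp} gives $L\bar Y=O(x^2)$. By Lemma \ref{l:linear},
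\[
|Y-\bar Y|+|\nabla(Y-\bar Y)|\leq Cx^2.
\]
With $\phi=\vartheta-\phi_0$, it follows that on $\p X_\epsilon$
\[
|\nabla u|^2-u^2=-4\beta\cos^2\phi+|d\vartheta|_{\wg}^2\sin^2\phi+O(\epsilon)\leq\lambda^{-2}+C\epsilon.
\]
Here we used $-4\beta\leq|d\vartheta|^2_{\wg}\leq\lambda^{-2}$. The right side is less than $\kappa^2$ for small $\epsilon$. Finally, as in \cite{Lee}, the Bochner formula gives
\[
\tfrac12\Delta(|\nabla u|^2-u^2)=|\nabla^2u-ug|^2\geq0,
\]
so the bound holds on all of $X_\epsilon$.
\end{proof}

\subsection{Existence of contracting solutions}

\begin{proposition}\label{p:existence}
Under Assumption \ref{a:main} and condition \eqref{e:a1}, one of the following holds.
\begin{enumerate}
\item There are a solution $a\in[a_1,1/\lambda]$ of \eqref{e:temp} and a closed manifold $N$ with $\Ric_{g_N}=(n-2)g_N$ such that $X$ is isometric to $\cB_a(N)$ and $(M,\wg)$ is isometric to $(S^1\times N,\lambda^2d\theta^2+g_N)$.
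\item There is $\eta>0$ such that, for every $a\in[a_1-\eta,a_1]$, there is a contracting solution $\Phi:X\to\Sigma_{a,0}$ with
\begin{equation}\label{e:limit}
s=x^{-1}+O(x),\qquad\theta=\vartheta+O(x^3)\qquad\text{as }x\to0.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
For each $\delta\in(0,\eta_0]$, fix $\epsilon(\delta)\leq\delta$ so small that Lemmas \ref{l:boundary} and \ref{l:start} apply. In this proof, \eqref{e:D} is always posed on $X_{\epsilon(\delta)}$.

We first note a compactness property. Let $\Phi_j$ be contracting solutions of \eqref{e:D} with $\delta_j\to0$ and $a_j\to a$. By \eqref{e:est} and the Lipschitz bound, they are locally bounded in $C^1$. In the coordinate $Y$, \eqref{e:main} is a semilinear elliptic system. By interior estimates, a subsequence converges in $C^\infty_{\rm loc}$ to a contracting solution $X\to\Sigma_{a,0}$, and the limit satisfies \eqref{e:limit}.

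Assume now that (1) fails.

\medskip\noindent\textbf{Claim.} There is $\eta\in(0,\eta_0]$ such that, for $(a,\delta)\in\mathcal P_\eta$ with $\delta>0$, no solution of \eqref{e:D} has $\max\|d\Phi\|=1$.

\medskip
Otherwise there are such solutions $\Phi_j$ with $\delta_j\to0$ and $a_j\to a\in[a_1,1/\lambda]$. The set $\{\|d\Phi_j\|=1\}$ is nonempty and closed. By Lemma \ref{l:boundary} it misses the boundary of the connected domain $X_{\epsilon(\delta_j)}$. Hence it contains a point $p_j$ which is not one of its interior points. By Proposition \ref{p:bochner}, $V$ is not of Kottler type near $s(p_j)$. In view of \eqref{e:V}, this forces
\[
k_0(a_j,\delta_j)>1-4\delta_j\qquad\text{and}\qquad s(p_j)\leq a_j+1.
\]
The first inequality and \eqref{e:a1} give $k_0(a,0)=1$. So $a$ solves \eqref{e:temp}, and $\Sigma_{a,0}$ is the cigar of Lemma \ref{l:rigid} with $\kappa=1/\lambda$. The second inequality and \eqref{e:est} keep the points $p_j$ in a fixed compact subset of $X$. A subsequential limit is therefore a contracting solution $X\to\Sigma_{a,0}$ which satisfies \eqref{e:limit} and has $\|d\Phi\|=1$ at some point. Lemma \ref{l:rigid} gives (1), a contradiction. This proves the claim.

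\medskip
Fix $\delta\in(0,\eta]$ and $\epsilon=\epsilon(\delta)$. Write \eqref{e:main} as
\[
LY=F_a(Y,dY).
\]
The function $F_a$ is smooth in $(Y,dY)$ and depends continuously on $a$. By Lemma \ref{l:start}, $F_\kappa=0$. For $Y\in\mathcal E:=C^1(X_\epsilon,\dR^2)$, let $\mathcal T_a(Y)$ be the solution $Y'$ of
\[
LY'=F_a(Y,dY)\ \text{ in }X_\epsilon,\qquad Y'=\bar Y\ \text{ on }\p X_\epsilon.
\]
By the $W^{2,p}$ estimates, $(a,Y)\mapsto\mathcal T_a(Y)$ is continuous and maps bounded subsets of $[a_1-\eta,\kappa]\times\mathcal E$ to relatively compact subsets of $\mathcal E$. By elliptic regularity, its fixed points are exactly the solutions of \eqref{e:D}.

Let $\Omega\subset[a_1-\eta,\kappa]\times\mathcal E$ be the set of pairs $(a,Y)$ such that $\|dY\|<1$ on $X_\epsilon$ with respect to the metric of $\Sigma_{a,\delta}$, and $|Y-\bar Y|<1$ on $\p X_\epsilon$. This set is relatively open. It is bounded, because $X_\epsilon$ is compact and connected and the cigars are uniformly complete by \eqref{e:Vasym}. A fixed point on the relative boundary of $\Omega$ would have $\max\|d\Phi\|=1$, which the claim excludes.

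By the homotopy invariance of the Leray--Schauder degree \cite{LS}, the degree of $I-\mathcal T_a$ on the slice $\Omega_a$ does not depend on $a$. The map $\mathcal T_\kappa$ is constant, and its value lies in $\Omega_\kappa$ by Lemma \ref{l:start}. So the degree is $1$, and \eqref{e:D} has a contracting solution for every $a\in[a_1-\eta,\kappa]$. Letting $\delta\to0$ with $a$ fixed, we obtain (2).
\end{proof}

\subsection{Extension of the circle map}\label{ss:extension}

\begin{proof}[Proof of Theorem \ref{t:general}]
Since $\lambda\geq\lambda_n$, \eqref{e:max} shows that \eqref{e:a1} holds for every $a_1\in(0,1/\lambda)$. If alternative (1) of Proposition \ref{p:existence} occurs, then \eqref{e:temp} has a solution. So $\lambda=\lambda_n$ and $a=a_n$, which is case (2) of the theorem.

Otherwise, for every small $a>0$ there is a contracting solution $\Phi:X\to\Sigma_{a,0}$ satisfying \eqref{e:limit}. For small $a$ we have $k=k_0>0$ and $V\leq s^2+k$. Hence
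\[
f=\log\frac{s+\sqrt{s^2+k}}{2}
\]
is a $1$-Lipschitz function on $X$. On the collar \eqref{e:FG}, the function $f-r$ is non-increasing in $r$, and it tends to $0$ by \eqref{e:limit}. So $f\geq r$ there. The complement of the collar is compact, and we conclude that
\[
f\geq-D\qquad\text{on }X,
\]
where $D$ depends only on $(X,g)$ and $\wg$, and not on $a$.

At the tip of $\Sigma_{a,0}$, the value of $f$ is $\log\big((a+\sqrt{a^2+k})/2\big)$. By \eqref{e:params}, this tends to $-\infty$ as $a\to0$. Therefore $\Phi$ misses the tip when $a$ is small. Then $\theta:X\to\dR/2\pi\dZ$ is defined everywhere, and by \eqref{e:limit} it extends continuously to $\bX$ with boundary value $\vartheta$.
\end{proof}

\section{Rigidity of Fillings of the Cylinder}\label{s:rigidity}

In this section, $(X,g)$ is a filling of $(M,[\wg])=(S^1\times S^{n-1},[\wg_\lambda])$. The coordinate $\vartheta$ is harmonic, $\lambda|d\vartheta|=1$, and $R_{\wg_\lambda}=(n-1)(n-2)$. So Assumption \ref{a:main} holds. If $(M,\wg_\lambda)$ is isometric to the product of a circle and an Einstein manifold $N$ of positive scalar curvature, then the kernel of the Ricci tensor identifies the circle factors. Hence $N$ is the round sphere.

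\subsection{Hyperbolic rigidity}

By Theorem \ref{t:WY}, $\pi_1(X)$ is cyclic and is generated by the boundary circle. A connected $j$-fold cover of $X$ is therefore a filling of $(S^1\times S^{n-1},[\wg_{j\lambda}])$.

\begin{lemma}\label{l:cover}
If $\pi_1(X)$ is infinite, then $(X,g)$ is isometric to $(S^1\times D^n,g_\lambda)$.
\end{lemma}

\begin{proof}
For each $j$, let $X_j$ be the connected $j$-fold cover of $X$. A ball in the universal cover $\widetilde X$ has at least the volume of its image in $X_j$. By Theorem \ref{t:LQS},
\[
\Vol(B_R(\tilde p))\geq\big(\cY(S^1\times S^{n-1},[\wg_{j\lambda}])/\cY_0\big)^{n/2}\Vol_{\dH^{n+1}}(B_R).
\]
These Yamabe constants tend to $\cY_0$ as $j\to\infty$ \cite{Kobayashi,Schoen}. Equality thus holds in Bishop's inequality for all $R$. Hence $\widetilde X=\dH^{n+1}$ and $X=\dH^{n+1}/\Gamma$.

For a metric of constant curvature $-1$, the expansion \eqref{e:FG} terminates: $h_x=\wg-x^2P+\frac14x^4P^2$ \cite[Chapter 7]{FG}. So $g$ and $g_\lambda$ have isometric collars. The fundamental group of the collar surjects onto that of each filling. Therefore $\Gamma$ and the holonomy group of $g_\lambda$ are both conjugate to the holonomy group of the collar, and the two quotients are isometric.
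\end{proof}

\begin{remark}
The Liouville theorems for flat conformal infinity in \cite{ChG,MWYZ} also proceed by forcing equality in the volume comparison.
\end{remark}

\begin{proof}[Proof of Theorem \ref{t:threshold}]
Let $\lambda\geq\lambda_n$ and apply Theorem \ref{t:general}. If $\vartheta$ extends to $\bX$, then the boundary circle has infinite order in $\pi_1(X)$, and Lemma \ref{l:cover} applies. Otherwise $\lambda=\lambda_n$ and $X$ is isometric to $\cB_{a_n}(S^{n-1})$. For $\lambda\leq\lambda_n$, the AdS-Schwarzschild fillings show that uniqueness fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:topology}]
Suppose that $X$ is not isometric to $(S^1\times D^n,g_\lambda)$. By Lemma \ref{l:cover}, $\pi_1(X)$ is cyclic of some finite order $j$. The universal cover is a simply connected filling of $(S^1\times S^{n-1},[\wg_{j\lambda}])$, so $j\lambda\leq\lambda_n$ by Theorem \ref{t:threshold}. The boundary of a compact contractible manifold is a homology sphere, and $S^1\times S^{n-1}$ is not. Hence the universal cover is not contractible, and $X$ is not aspherical.
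\end{proof}

\subsection{The mass bound}

\begin{proof}[Proof of Theorem \ref{t:mass}]
Put $\mu_+=a_+^{n-2}(1+a_+^2)$. Since $\mathfrak m\equiv\mu_+$ on $\cB_{a_+}(S^{n-1})$, it suffices to prove that $\mathfrak m<\mu_+$ everywhere for any other filling $X$.

We have $a_+<2/(n\lambda)<1/\lambda$. On $[a_+,1/\lambda]$ we have $k_0(a,0)\leq1$, with equality only at $a_+$. Apply Proposition \ref{p:existence} with $a_1=a_+$. Alternative (1) is excluded. So for some $a\in(a_-,a_+)$ there is a contracting map $\Phi:X\to\Sigma_{a,0}$ satisfying \eqref{e:limit}. For this $a$ we have $k_0>1$, so $k=1$ and
\[
V=s^2+1-\mu s^{2-n}\qquad\text{for }s\geq a+1.
\]
By \eqref{e:params}, $\mu$ is an increasing function of $a$ on $(0,(n-1)/(n\lambda))$, and this interval contains $a_+$. Hence $\mu<\mu_+$.

Let $\varrho$ be as in Section \ref{ss:models}. Then $\varrho\circ\Phi$ is $1$-Lipschitz and $\varrho\circ\Phi-r\to0$. As in Section \ref{ss:extension}, it follows that $\varrho\circ\Phi\geq r$ on the collar. For small $x$ and $y\in S^{n-1}$, consider the circle $\{x\}\times S^1\times\{y\}$. Its image lies in $\{\varrho\geq-\log x\}$ and winds once around the tip. Since $V$ is increasing and $\Phi$ is contracting, the length of the circle is at least $2\pi\lambda\sqrt V\big|_{\varrho=-\log x}$. By \eqref{e:Vexp}, this means that
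\begin{multline*}
\frac1{2\pi}\int_0^{2\pi}\Big[\Big(1+\frac{x^2}4\Big)^2+x^nT(E,E)+o(x^n)\Big]^{1/2}d\vartheta\\
\geq\Big[\Big(1+\frac{x^2}4\Big)^2-\frac{n-1}n\,\mu x^n+o(x^n)\Big]^{1/2}.
\end{multline*}
Letting $x\to0$, we obtain $\mathfrak m(y)\leq\mu<\mu_+$.
\end{proof}

\subsection{The Weyl energy gap}

\begin{proof}[Proof of Theorem \ref{t:weyl}]
By Theorems \ref{t:threshold} and \ref{t:topology}, $\lambda\leq1/\sqrt3$ and $b_1(X)=0$. By Theorem \ref{t:WY}, $X$ is orientable. With rational coefficients, $H_3(X)\cong H^1(\bX,M)=0$, because $M$ is connected. Also $H_3(\bX,M)\cong H^1(X)=0$, so $H_2(M)$ injects into $H_2(X)$. Therefore
\[
\chi(X)=1+b_2(X)\geq2.
\]

We next bound the renormalized volume. Here $J=\frac12$, and the coefficient of $x^3$ in $h_x$ is trace-free \cite{FG}. So the area and the mean curvature $3c$ of $\p X_\epsilon$ satisfy
\[
|\p X_\epsilon|=8\pi^2\lambda\,\epsilon^{-3}\Big(1-\frac{\epsilon^2}4+o(\epsilon^3)\Big),\qquad c=1+\frac{\epsilon^2}6+o(\epsilon^3).
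\]
Write $c=\coth\ell$. The Heintze--Karcher comparison \cite{HK} bounds $\Vol_g(X_\epsilon)$ by the integral over $\p X_\epsilon$ of
\[
\int_0^\ell\frac{\sinh^3t}{\sinh^3\ell}\,dt=c-\frac23c^3+\frac23(c^2-1)^{3/2}=\frac13-\frac{\epsilon^2}6+\frac{2\epsilon^3}{9\sqrt3}+o(\epsilon^3).
\]
Thus
\[
\Vol_g(X_\epsilon)\leq8\pi^2\lambda\Big(\frac1{3\epsilon^3}-\frac1{4\epsilon}+\frac2{9\sqrt3}\Big)+o(1).
\]
The divergent terms agree with those of $\Vol_g(X_\epsilon)$, so $\mathcal V\leq16\pi^2\lambda/(9\sqrt3)$. The result now follows from Theorem \ref{t:CGB}.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{A sharp threshold for existence}
If the cross-section does not bound, then $\lambda_n$ separates existence from non-existence.

\begin{corollary}\label{c:existence}
Let $(N^{n-1},g_N)$ be a closed connected manifold with $\Ric_{g_N}=(n-2)g_N$ which is not the boundary of a compact manifold. Then $(S^1\times N,[\lambda^2d\vartheta^2+g_N])$ has a Poincar\'e-Einstein filling if and only if $\lambda\leq\lambda_n$. For $\lambda=\lambda_n$ the filling is unique.
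\end{corollary}

\begin{proof}
Suppose that $\vartheta$ extends continuously to $\bX$. Then it extends smoothly, and the preimage of a regular value is a compact manifold with boundary $N$. So case (1) of Theorem \ref{t:general} cannot occur. This gives non-existence for $\lambda>\lambda_n$ and uniqueness for $\lambda=\lambda_n$. For $\lambda\leq\lambda_n$, the spaces $\cB_a(N)$ are fillings.
\end{proof}

The corollary applies whenever $\chi(N)$ is odd, for instance to $\mathbb{RP}^2$ and $\mathbb{CP}^2$. These conformal manifolds have positive Yamabe constant, and they bound $D^2\times N$. In contrast with \cite{GH,GHS}, the underlying manifold of the filling is not prescribed.

\subsection{The Weyl energy of AdS-Schwarzschild}
Let $n=3$. The space $\cB_a(S^2)$ has $\mathcal V=\frac{4\pi^2}3\lambda a(1-a^2)$; see \cite[Section 5.2]{CYZ}. By \eqref{e:temp} and Theorem \ref{t:CGB},
\[
\int_{\cB_a(S^2)}|W|^2\dvol=16\pi^2\,\frac{(1+a^2)^2}{1+3a^2}.
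\]
This tends to $16\pi^2$ as $a\to0$, so the first bound in Theorem \ref{t:weyl} is asymptotically sharp as $\lambda\to0$. The minimum over the family is $128\pi^2/9$, attained at the critical radius.

\section{Discussions and Questions}\label{s:questions}

Theorem \ref{t:threshold} classifies the fillings of the cylinder for $\lambda\geq\lambda_n$. In the remaining range, Theorems \ref{t:topology}, \ref{t:mass} and \ref{t:weyl} restrict the fillings but do not classify them.

\begin{question}\label{q:three}
For $\lambda<\lambda_n$, does $(S^1\times S^{n-1},[\wg_\lambda])$ have exactly three Poincar\'e-Einstein fillings?
\end{question}

A positive answer would include the uniqueness of AdS-Schwarzschild among static vacuum black holes with connected non-degenerate horizon and spherical infinity. This is described as an open problem in \cite{HW}, already for $n=3$. A proof would also have to use the roundness of the sphere. Indeed, Delay \cite{Delay} constructed fillings of $S^1\times N$, for certain Einstein manifolds $N$, which bifurcate from $\cB_a(N)$ and have less symmetry. The argument of Section \ref{s:maps} uses only the scalar curvature of the cross-section, so it cannot distinguish these cases.

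Finally, we do not know the best absolute constant in Theorem \ref{t:weyl}. By Section \ref{s:examples}, it lies between $112\pi^2/9$ and $128\pi^2/9$.

\begin{question}
Does the critical AdS-Schwarzschild space minimize the Weyl energy among all non-hyperbolic fillings of the products $S^1\times S^2$?
\end{question}

\end{document}
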